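\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mm}{\operatorname{MM}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}

\title{Dynamic Smith Form, Deterministic Reachability,\\ and Faster Exact Distances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Algebraic dynamic graph algorithms use randomness to keep numbers short and to make matrices generic. We give a deterministic tool that needs neither. It maintains the Smith normal form, the determinant and the exact inverse of an $n\times n$ matrix over $\Z$ or $\F[x]$. If the entries of the matrix and of its inverse have magnitude $2^{O(d)}$ (degree $O(d)$, respectively), an entry update or query takes $\Ot(dn^{1.536})$ bit operations (field operations) in the worst case. We obtain:
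\begin{itemize}
\item \emph{deterministic} fully dynamic reachability and $(1+\epsilon)$-approximate distances in digraphs in $O(n^{1.536})$ time per operation, where the published deterministic bound was $O(n^{1.969})$;
\item the Frobenius form of an \emph{arbitrary} matrix over any field, maintained in $\Ot(n^2)$ time per rank-1 update or $O(n^{1.536})$ time per entry update, which was known only for generic matrices;
\item subquadratic fully dynamic algorithms for minimum-weight perfect matching in general graphs with small weights, and for counting spanning trees exactly.
\end{itemize}
By a separate argument we maintain exact distances in unweighted digraphs in $O(n^{1.506})$ randomized time per operation, improving on~\cite{BKP26}.
\end{abstract}

\section{Introduction}
Many of the best dynamic graph algorithms are algorithms for a matrix. Reachability, matchings and distances can be read from the inverse of a matrix attached to the graph, and an edge update changes one or two entries of that matrix~\cite{San04,San07,BNS19}. The exact inverse is large, however. Its entries are quotients of $n$-digit integers or of degree-$n$ polynomials, and this factor of $n$ cancels the gain over recomputation. One usually computes modulo a random prime, which gives up determinism, and truncates the polynomials, which gives up long paths.

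Karczmarz and Sankowski~\cite{KS23} proposed to use a normal form instead. The Frobenius normal form (FNF) of $A\in\F^{n\times n}$ is the block-diagonal matrix of companion matrices of the invariant factors of $A$, given with a similarity transform and its inverse. It describes all of $(xI-A)^{-1}$ in $O(n^2)$ space. Their dynamic algorithms, and the later subquadratic one of van den Brand, Karczmarz and Patel~\cite{BKP26}, require $A$ to be \emph{generic}, that is, to have one nontrivial invariant factor.

We remove this requirement and extend the approach to integer and polynomial matrices. Our primitive is the \emph{Smith normal form}. It writes a nonsingular matrix $P$ over $\Z$ or $\F[x]$ as $U\operatorname{diag}(s_1,\dots,s_n)V$, with $U,V$ unimodular and $s_{i+1}\mid s_i$. The $s_i$ are the invariant factors of $P$. The FNF corresponds to $P=xI-A$.

\paragraph{Dynamic oracles.} A fully dynamic oracle processes edge insertions and deletions interleaved with queries about arbitrary vertex pairs. Graph search answers a query in $O(n^2)$ time, so the aim is to make both operations subquadratic. All our bounds are worst-case.

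\subsection{State of the art}
Let $\mm(a,b,c)$ be the cost of multiplying $a\times b$ and $b\times c$ matrices, and put
\[
T(n)=\min_{1\le k\le n}\bigl(nk+n\cdot\mm(n,k,k)/k^2\bigr).
\]
The bounds of~\cite{ADW25} give $T(n)=O(n^{1.58})$, and those of 2026 give $T(n)=O(n^{1.536})$; see Section~\ref{s:prelim}. Other exponents in this subsection are quoted as published.

\paragraph{Dynamic normal forms.} Frandsen and Sankowski~\cite{FS11} process a rank-1 update of a matrix with $m$ nontrivial invariant factors in $\Ot(mn^2)$ time, with an implicit transform. For $m=1$, \cite{KS23} update the transform explicitly in $\Ot(n^2)$ time, and \cite{BKP26} process an entry update in $\Ot(T(n))$ time. Both algorithms are randomized. The latter answers, for generic matrices, the question of~\cite{FS11} whether the characteristic polynomial can be maintained in subquadratic time. It leaves general matrices open.

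\paragraph{Deterministic reachability.} With randomization, reachability takes $O(n^{1.407})$ time per operation~\cite{BNS19}. Whether a deterministic subquadratic algorithm exists was open until van den Brand and Karczmarz~\cite{BK23} obtained $O(n^{1.969})$, even for exact single-source distances. We know of no faster published deterministic algorithm.

\paragraph{Weights and counting.} Running the dynamic determinant of~\cite{BNS19} on full-length entries costs $\Ot(Wn^{2.407})$ per update for perfect matching with weights up to $W$, and $\Ot(n^{2.407})$ bit operations for counting spanning trees. This is slower than recomputation~\cite{CGS15}. We know of no earlier subquadratic bound for either problem, even with weights $0$ and $1$.

\paragraph{Exact distances.} For unweighted digraphs, \cite{KS23} achieve $O(n^{1.673})$, and the best known bound is $\Ot(T(n))$~\cite{BKP26}. With weights in $\{1,\dots,W\}$ the latter becomes $\Ot(T(nW))$. Neither handles zero or negative weights.

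\subsection{Our results}
\paragraph{Smith form toolbox.} Time means bit operations over $\Z$ and field operations over $\F[x]$. The degree of $f/g$ is $\deg f-\deg g$.

\begin{theorem}\label{t:smith}
Let $P$ be a nonsingular $n\times n$ matrix over $\Z$, or over $\F[x]$ for any field $\F$, and let $d\ge1$. Suppose that at all times the entries of $P$ and $P^{-1}$ have absolute value at most $4^d$ (degree at most $d$, respectively). After polynomial preprocessing, one can deterministically maintain $\det P$ and all invariant factors of $P$, and return any entry of $P^{-1}$ exactly:
\begin{enumerate}
\item under entry updates, with $\Ot(d\cdot T(n))$ update and query time;
\item under updates $P:=P+uv^T$, where the entries of $u,v$ obey the same bound, with $\Ot(dn^2)$ update time and $\Ot(dn)$ query time.
\end{enumerate}
\end{theorem}
The hypothesis bounds only the magnitude of the inverse. Its numerators and denominators may have $\Theta(dn)$ digits.

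\begin{theorem}\label{t:fnf}
Let $A\in\F^{n\times n}$ be any matrix over any field. Given an FNF of $A$ and $a,b\in\F^n$, an explicit FNF of $A+ab^T$ can be computed deterministically in $\Ot(n^2)$ time.

Moreover, after $\Ot(n^\omega)$ preprocessing, all invariant factors of $A$ can be maintained deterministically in $\Ot(T(n))$ time per entry update. In the same time one can query $(A^1)_{i,j},\dots,(A^n)_{i,j}$.
\end{theorem}
Thus the bounds of~\cite{KS23,BKP26} hold without genericity, randomness or a large field, and the question of~\cite{FS11} has a positive answer for all matrices.

\paragraph{Applications to graphs.} The integer case gives deterministic algorithms.

\begin{theorem}\label{t:det}
There are deterministic fully dynamic data structures, with polynomial preprocessing and the following update and query times, for:
\begin{enumerate}
\item reachability in digraphs, in $\Ot(T(n))=O(n^{1.536})$ time;
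\item $(1+\epsilon)$-approximate distances in digraphs with weights in $\{1,\dots,W\}$, for $0<\epsilon\le1$, in $\Ot(W\cdot T(n)/\epsilon)$ time;
\item the exact number of spanning trees of a graph that stays connected, in $\Ot(T(n))$ time.
\end{enumerate}
\end{theorem}
Most of the gain over $O(n^{1.969})$ is independent of recent progress on matrix multiplication, since $T(n)=O(n^{1.58})$ without it. The polynomial case handles weights.

\begin{theorem}\label{t:weights}
For integer weights in $[-W,W]$, there are Monte Carlo fully dynamic data structures with polynomial preprocessing and $\Ot(W\cdot T(n))$ update and query time for:
\begin{enumerate}
\item the minimum weight of a maximum-cardinality matching in a general graph, and in fact the set of all weights of such matchings;
\item negative cycle detection in a digraph, and exact distances when there is no negative cycle.
\end{enumerate}
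\end{theorem}

Finally, we go below $T(n)$ for unweighted distances.

\begin{theorem}\label{t:dist}
Let $4\le 2k\le r\le n$. There is a Monte Carlo fully dynamic exact distance oracle for unweighted digraphs with $\Ot(n^\omega)$ preprocessing and update and query time
\[
\Ot\Bigl(nk+r^2+\frac{n}{rk}\mm(n,r,k)\Bigr).
\]
For suitable $k$ and $r$ this is $O(n^{1.506})$.
\end{theorem}
The choice $r=2k$ recovers the bound of~\cite{BKP26}, and the gain comes from $r=\sqrt{nk}$. Under the older matrix multiplication bounds the exponent drops from $1.58$ to $1.556$. Under the new ones it drops from $1.536$ to $1.506$.

Three gaps remain. We do not get below $n^{1.5}$, our exact distances are randomized, and our deterministic reachability is still slower than the randomized algorithm.

\subsection{Technical overview}
\paragraph{Labels.} Let $N=\Ot(dn)$ bound the length of $\det P$. Every row and every column gets a label of length $O(N)$, an element of the module $\bigoplus_i R/(s_i)$, where $R$ is $\Z$ or $\F[x]$. Pairing two labels gives an entry of $P^{-1}$ modulo $R$. After scaling $P$, this determines the entry. The representation is the outer product adjoint formula of Storjohann~\cite{Sto15}; see also~\cite{BLS23}. Our contribution is to update it.

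\paragraph{One update.} The Sherman--Morrison correction can be represented by one more cyclic summand. We then remove the redundancy by two reductions, much as in Kalman's minimal realization~\cite{Kal63}. Each reduction first puts one element in a classical staircase form (cf.~\cite{Bir35}). We do this with operations between \emph{adjacent} invariant factors only. An update is therefore a short program that transforms a label in $\Ot(N)$ time, however many invariant factors there are.

\paragraph{Many updates.} As in~\cite{BKP26}, we postpone $k$ changes of basis and then apply them together. Their Toeplitz-like representation is designed for a single companion block over a field, so we need another one. Because our programs are local, all but the first $2k$ coordinates can be processed in blocks of $k$ by matrix multiplication. We cut the first $2k$ coordinates into $O(k)$ digits, on which the update is linear up to $k$ short carries. This replaces the structured matrix products of~\cite{BJS08,BKP26}.

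\paragraph{From matrices to graphs.} An entry of $(\beta I-A)^{-1}$ is a sum of positive terms, one per walk. We know it exactly, so no random identity test is needed. For Theorem~\ref{t:dist} we return to hitting sets~\cite{UY91}. Earlier oracles~\cite{BFN22,KS23} refresh the polynomials between all hitting set vertices after every update. We leave these updates pending, and run a search that reads only logarithmically many coefficients of each stored polynomial.

\subsection{Further related work}
Deterministic $(1+\epsilon)$-approximate distances at the speed of the dynamic inverse are known for \emph{undirected} unweighted graphs~\cite{BFN22}. The hinted matrix-vector conjectures of~\cite{BNS19}, which were proposed to explain the cost of algebraic dynamic algorithms, have been refuted for thin hints~\cite{AV26}. We do not use those techniques.

\section{Preliminaries}\label{s:prelim}
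Let $R$ be $\Z$ or $\F[x]$, with fraction field $K$. For $\Z$, put $X=4$ and use the ordinary absolute value. For $\F[x]$, put $X=x$ and $|y|=4^{\deg y}$. The \emph{length} of $a\in R$ is its number of base-$X$ digits. Arithmetic and extended gcds on elements of length $\ell$ cost $\Ot(\ell)$. Matrix products with such entries cost $\Ot(\ell\cdot\mm(a,b,c))$. We write $\equiv$ for equality in $K/R$, and call $y\in K$ \emph{small} if $|y|\le1/4$.

\begin{fact}\label{f:round}
An element $y\in K$ can be recovered from its class in $K/R$ and any $q$ with $|y-q|<1/2$. In particular, a small element can be recovered from its class.
\end{fact}
\begin{proof}
Division with remainder gives a representative of the class of $y-q$ of absolute value at most $1/2$. It differs from $y-q$ by an element of $R$ of absolute value below $1$, hence by $0$.
\end{proof}

\begin{fact}[cf.~\cite{SM98}]\label{f:stab}
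Given $a,b,s\in R$ with $s\ne0$, one can find in near-linear time a divisor $c$ of $s$ with $\gcd(a+cb,s)=\gcd(a,b,s)$.
\end{fact}
\begin{proof}
Divide $a,b,s$ by their gcd. Let $c$ be the largest divisor of $s$ coprime to $a$, namely $s/\gcd(a^e\bmod s,s)$ with $e$ twice the length of $s$. Every prime factor of $s$ divides exactly one of $a$ and $cb$.
\end{proof}

Write $\omega(a,b,c)$ for the exponent of $\mm(n^a,n^b,n^c)$. Numerical exponents are computed from
\[
\omega(a,b,c)\le (ab+bc+ca)^2/(4abc),
\]
the rectangular form~\cite{Uzn26,ABZ26} of $\omega\le9/4$~\cite{Ope26}. Nothing else depends on this bound. Taking $k=n^{0.5359}$ gives $T(n)=O(n^{1.536})$. In Theorem~\ref{t:dist} take $k=n^{0.5059}$ and $r=\sqrt{nk}$.

Monte Carlo results hold with high probability (w.h.p.) over polynomially many operations. Their outputs are determined by the graph, so correct outputs reveal nothing about the random choices.

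\section{Smith form and labels}
For $m\ne0$ let $C_m=m^{-1}R/R\subseteq K/R$. The \emph{order} of a module element is a generator of its annihilator. Orders and gcds are taken up to units. A \emph{chain} is a sequence $s=(s_i)$ of nonzero elements of $R$ with $s_{i+1}\mid s_i$. Put
\[
M(s)=\bigoplus_i C_{s_i},\qquad [\xi,\zeta]=\sum_i s_i\xi_i\zeta_i\in K/R\quad\text{for }\xi,\zeta\in M(s).
\]
This pairing is symmetric and $R$-bilinear. It does not depend on representatives, because $s_i\xi_i,s_i\zeta_i\in R$.

A \emph{labeling} of a nonsingular $P\in R^{n\times n}$ consists of a chain $s$ with $\prod_i s_i=\det P$ up to a unit, row labels $\rho_1,\dots,\rho_n\in M(s)$ and column labels $\lambda_1,\dots,\lambda_n\in M(s)$, such that
\[
(P^{-1})_{i,j}\equiv[\rho_i,\lambda_j]\quad\text{for all }i,j.
\]
For $f\in R^n$ write $\lambda(f)=\sum_j f_j\lambda_j$ and $\rho(f)=\sum_i f_i\rho_i$. Note that $s_1P^{-1}$ has entries in $R$.

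\begin{lemma}\label{l:min}
In any labeling, $\lambda\colon R^n\to M(s)$ is onto with kernel $PR^n$, and $\rho$ is onto with kernel $P^TR^n$. Hence the non-units in $s$ are exactly the non-unit invariant factors of $P$.
\end{lemma}
\begin{proof}
If $\lambda(f)=0$ then $P^{-1}f\equiv0$, so $f\in PR^n$. Thus $R^n/PR^n$ is a quotient of the submodule $\lambda(R^n)$ of $M(s)$. Both $R^n/PR^n$ and $M(s)$ have cardinality $|\det P|$ over $\Z$, or dimension $\deg\det P$ over $\F[x]$. So the submodule is all of $M(s)$ and the quotient map is an isomorphism. The case of $\rho$ is symmetric.
\end{proof}

We may therefore assume $s=(s_1,\dots,s_n)$. For matrices with entries of length $O(d)$, fix $N=\Theta(n(d+\log n))$ bounding the length of the determinant. The chain has total length $O(N)$, so $s_i$ has length $O(N/i)$. A pairing takes $\Ot(N)$ time, by summing from $i=n$ down to $1$.

\begin{lemma}\label{l:fnf}
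An FNF of $A\in\F^{n\times n}$ and a labeling of $xI-A$ can be obtained from each other in $\Ot(n^2)$ time.
\end{lemma}
\begin{proof}
In the $\F$-basis $x^a/s_l$, $0\le a<\deg s_l$, of $M(s)$, multiplication by $x$ is the block companion matrix $F$ of $s$. For $\xi\in M(s)$ let $\xi^*(\zeta)$ be the coefficient of $x^{-1}$ in the expansion of $[\xi,\zeta]$ at infinity. The coordinates of $\xi^*$ are the first $\deg s_l$ expansion coefficients of each $\xi_l$. So $\xi\mapsto\xi^*$ is a bijection onto the $\F$-linear functionals, computable both ways in $\Ot(n)$ time.

Let $\Lambda$ have columns $\lambda_j$ and let $\Lambda'$ have rows $\rho_i^*$. Since $(xI-A)^{-1}=\sum_{a\ge0}A^ax^{-a-1}$, the labeling condition says that $A^a=\Lambda'F^a\Lambda$ for all $a\ge0$. Equivalently, $\Lambda'=\Lambda^{-1}$ and $A=\Lambda^{-1}F\Lambda$.
\end{proof}

\section{Maintaining a labeling under rank-1 updates}
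A \emph{ladder} is a straight-line program over $K/R$ of the following kind. Its \emph{wires} are its inputs and its gates. A gate computes $\alpha y+\beta y'$ from earlier wires $y,y'$ and constants $\alpha,\beta\in R$. Every wire has a \emph{level} in $\{0,\dots,n\}$, and each level has $O(1)$ wires. A gate on level $i$ reads only levels $i-1,i,i+1$, and its constants have length $O(N/(i+1))$. Coordinate $i$ of the input and of the output lies on level $i$.

\begin{lemma}\label{l:reduce}
Let $(s_0,\dots,s_n)$ be a chain of total length $O(N)$. Let $a\in M(s)$ have order $o$, and let $a^\perp=\{\xi:[\xi,a]=0\}$. In $\Ot(N)$ time one can compute a chain $\bar s$ with $\bar s_i\mid s_i$ and $\prod\bar s_i=\prod s_i/o$, and ladders for linear maps $\varphi\colon M(s)\to M(\bar s)$ and $\psi\colon a^\perp\to M(\bar s)$, such that $\psi$ is injective and
\[
[\psi(\xi),\varphi(\zeta)]=[\xi,\zeta]\quad\text{for all }\xi\in a^\perp,\ \zeta\in M(s).
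\]
On these inputs, every wire on level $i$ lies in $C_{s_i}$.
\end{lemma}
\begin{proof}
Each of the following moves applies one automorphism of $M(s)$ to $\zeta$ and another to $\xi$, and preserves $[\xi,\zeta]$:
\begin{align*}
\text{(A)}&& \zeta_{i+1}&:=\zeta_{i+1}+c(s_i/s_{i+1})\zeta_i, & \xi_i&:=\xi_i-c\xi_{i+1};\\
\text{(B)}&& \zeta_i&:=\zeta_i+c\zeta_{i+1}, & \xi_{i+1}&:=\xi_{i+1}-c(s_i/s_{i+1})\xi_i;\\
\text{(C)}&& \zeta_i&:=(c^{-1}\bmod s_i)\zeta_i, & \xi_i&:=c\xi_i,\quad\text{where }\gcd(c,s_i)=1.
\end{align*}
Both ladders start with moves that normalize $a$, which is transformed like $\zeta$. At any moment write $a_i=z_i/s_i$, $g_i=\gcd(z_i,s_i)$ and $o_i=s_i/g_i$. All constants come from Fact~\ref{f:stab}.

For $i=0,\dots,n-1$, use (A) to replace $g_{i+1}$ by $\gcd(z_{i+1},z_i,s_{i+1})$. Afterwards $g_{i+1}\mid g_i$ for all $i$.

For $i=n-1,\dots,0$, use (B) to replace $g_i$ by $\gcd(g_i,(s_i/s_{i+1})g_{i+1})$. This gives $o_{i+1}\mid o_i$. The current $g_{i+1}$ divides its previous value, and so divides both arguments of this gcd. Thus $g_{i+1}\mid g_i$ holds again.

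Now $a_i=w/o_i$ with $w$ coprime to $o_i$. Choose $c$ congruent to $w$ modulo $o_i$ and coprime to $s_i$, and apply (C). We have reached
\[
a_i=1/o_i,\qquad s_i=g_io_i,\qquad g_{i+1}\mid g_i,\qquad o_{i+1}\mid o_i,\qquad o_0=o.
\]
Put $o_{n+1}=1$ and $\bar s_i=g_io_{i+1}$. This chain has the required product, and $s_{i+1}\mid\bar s_i\mid s_i$. With $\zeta_{n+1}=0$, finish the ladders by
\[
\varphi_i=(o_i/o_{i+1})\zeta_i-\zeta_{i+1},\qquad \psi_0=\xi_0,\qquad \psi_i=\xi_i+(g_{i-1}/g_i)\psi_{i-1}.
\]
We have $\bar s_i\varphi_i=s_i\zeta_i-\bar s_i\zeta_{i+1}=0$. If $\xi\in a^\perp$, then $\sum_l g_l\xi_l=0$, so
\[
g_i\psi_i=\sum_{l\le i}g_l\xi_l=-\sum_{l>i}g_l\xi_l.
\]
The last sum is annihilated by $o_{i+1}$, so $\psi_i\in C_{\bar s_i}$. The map $\psi$ is unitriangular, hence injective. Finally, computing with representatives and taking $\psi_{-1}=0$,
\[
\sum_i\bar s_i\psi_i\varphi_i=\sum_i\zeta_i\bigl(s_i\psi_i-g_{i-1}o_i\psi_{i-1}\bigr)=\sum_i s_i\xi_i\zeta_i.
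\]
The construction spends $\Ot(N/(i+1))$ time on level $i$.
\end{proof}

\begin{lemma}\label{l:update}
Fix a labeling of $P$, and let $P'=P+\delta uv^T$ be nonsingular, with $\delta\in R$ and $u,v\in R^n$. Put $\gamma=1+\delta v^TP^{-1}u=\det P'/\det P$ and $s_0=s_1^2\gamma$. Given $s$, $\delta$, $\gamma$, $\lambda(u)$ and $\rho(v)$, one can compute in $\Ot(N)$ time a chain $s'$ with $s'_{i+1}\mid s_i$ and two ladders with the following property. On the inputs
\[
\lambda_j^+=\Bigl(\frac{(v^TP^{-1})_j}{s_1\gamma},\ \lambda_j\Bigr),\qquad
\rho_i^+=\Bigl(\frac{-\delta(P^{-1}u)_i}{s_1\gamma},\ \rho_i\Bigr),
\]
respectively, they output the labels of a labeling of $P'$ with chain $s'$. On these inputs, every wire on level $i$ lies in $C_{s_{\max(i-1,0)}}$.
\end{lemma}
\begin{proof}
Since $s_1\gamma\in R\setminus\{0\}$, the sequence $s^+=(s_0,\dots,s_n)$ is a chain. Its total length is $O(N)$, and $\lambda^+_j,\rho^+_i\in M(s^+)$. The Sherman--Morrison formula gives
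\[
[\rho_i^+,\lambda_j^+]\equiv(P^{-1})_{i,j}-\delta(P^{-1}u)_i(v^TP^{-1})_j/\gamma=(P'^{-1})_{i,j}.
\]
The product of $s^+$ is $s_1^2\det P'$, so we must remove a factor $s_1^2$. Consider the elements
\[
a=(1/s_1,\ \delta\lambda(u)),\qquad b=(-1/s_1,\ \rho(v))
\]
of $M(s^+)$. Both have order $s_1$. Direct substitution gives
\[
[\rho_i^+,a]=0,\qquad [b,\lambda_j^+]=0,\qquad [b,a]\equiv-\gamma+\delta v^TP^{-1}u\equiv0.
\]
Apply Lemma~\ref{l:reduce} to $a$, using $\varphi$ on the column labels and $\psi$ on the row labels and on $b$. The element $\psi(b)$ has order $s_1$ and pairs to zero with every new column label. Apply Lemma~\ref{l:reduce} to $\psi(b)$, with rows and columns exchanged.

Both steps preserve the pairings between labels, and each divides the product of the chain by $s_1$. We obtain a labeling of $P'$ whose chain has $n+1$ elements. By Lemma~\ref{l:min} the last of them is a unit. Drop it and move every other coordinate up by one level.
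\end{proof}
The relation $s'_{i+1}\mid s_i$ is the classical interlacing of invariant factors~\cite{Tho80}.

\begin{proof}[Proof of Theorem~\ref{t:smith}(2)]
Multiply $P$ by $X^e$, where $e=2d+1+\lceil\log_4n\rceil$. This multiplies every invariant factor by $X^e$. An update now has $\delta=X^e$, and all entries of $P^{-1}$, $P^{-1}u$ and $v^TP^{-1}$ are small. So each is recovered from one pairing. Computing $\lambda(u)$, $\rho(v)$ and $\gamma$, and running the ladders on all $2n$ labels, takes $\Ot(nN)$ time. The determinant is multiplied by $\gamma$.

For the initial labeling, choose a permutation matrix $\Pi$ such that $\Pi^{-1}P$ has nonzero leading principal minors. It has the labeling with all $s_i=1$. Replace its columns by those of $P$ in order. Every intermediate matrix is nonsingular, so Lemma~\ref{l:update} applies. Here we compute the inverses directly, in polynomial time.
\end{proof}

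\section{Applying a batch of entry updates}
Let $k\le n/3$ and $P_t=P_{t-1}+\delta_te_{i_t}e_{j_t}^T$ for $t=1,\dots,k$. Assume that all $P_t$ have entries of length $O(d)$ and inverses with small entries. Starting from a labeling $(s,\rho,\lambda)$ of $P_0$, Lemma~\ref{l:update} defines labelings $(s^t,\rho^t,\lambda^t)$ of $P_t$.

The \emph{record} of update $t$ consists of its ladders, chains and scalars, and the two labels $\lambda^{t-1}_{i_t}$ and $\rho^{t-1}_{j_t}$. It lets us \emph{push} any label through the update in $\Ot(N)$ time. Indeed, for $\lambda_j^{t-1}$ the level-$0$ input is $\kappa_t(P_{t-1}^{-1})_{j_t,j}$ with a known $\kappa_t\in K$, and this entry of the inverse is recovered from $[\rho^{t-1}_{j_t},\lambda^{t-1}_j]$. Row labels are symmetric.

\begin{lemma}\label{l:batch}
Given the labeling of $P_0$ and the $k$ records, all labels of $P_k$ can be computed in $\Ot\bigl(Nk^2+(N/k)\mm(n,k,k)\bigr)$ time.
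\end{lemma}
\begin{proof}
We treat column labels; for row labels, transpose all matrices. Concatenate the $k$ ladders into one program $\Gamma$, with $O(k)$ wires per level. Its inputs are a label and the level-$0$ inputs $\eta_1,\dots,\eta_k$.

For $f\in R^n$, the \emph{run of $f$} is the evaluation of $\Gamma$ on $\lambda(f)$ and $\eta_t=\kappa_t(P_{t-1}^{-1}f)_{j_t}$. Runs are linear in $f$. Hence ladder $t$ outputs $\lambda^t(f)$, and the bounds on wires in Lemma~\ref{l:update} hold in every run. Thus a wire on level $i$ lies in $C_m$ for a known \emph{modulus} $m$ of length $O(N/(i+1))$. By interlacing, it lies in $C_{s_{i-k}}$ if $i>k$. We want the outputs of the runs of $e_1,\dots,e_n$.

\paragraph{Step 1: the levels above $2k$.} Let block $0$ consist of the levels up to $2k$. For $c\ge1$, let block $c$ consist of the levels in $((c+1)k,(c+2)k]$, and put $\sigma_c=s_{ck}$. This element has length $O(N/(ck))$, and in every run the wires on levels at least $(c+1)k$ lie in $C_{\sigma_c}$.

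Let $z_c$ be the part of the input label in block $c$. Let $D_c$ be the wires of block $c-1$ read by block $c$, and $U_c$ the wires of block $c$ read by block $c-1$. Each of these lists has $O(k)$ entries. Going from the last block to block $1$, we construct matrices $Q_c,A_c$ over $R$, reduced modulo $\sigma_c$, such that in every run
\begin{equation}\label{e:tail}
U_c=Q_cD_c+p_c,\qquad\text{where }p_c=A_c(z_c,p_{c+1}).
\end{equation}
The entries of $p_c$ lie in $C_{\sigma_c}$. Moreover, $Q_c$ makes a wire of $U_c$ depend only on wires of $D_c$ that precede it in $\Gamma$. Beyond the last block all lists are empty.

Suppose this is done for $c+1$. Form a program $\Gamma_c$ from the gates of block $c$, adding gates that compute $U_{c+1}$ as $Q_{c+1}D_{c+1}+p_{c+1}$. By the precedence property, $\Gamma_c$ is a straight-line program in the order of $\Gamma$. It has $O(k^2)$ gates, and it reproduces the wires of block $c$ in every run.

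For $c\ge1$, the inputs of $\Gamma_c$ are $z_c,p_{c+1},D_c$, all with entries in $C_{\sigma_c}$. Express every wire as a linear combination of these $O(k)$ inputs, with coefficients modulo $\sigma_c$. This takes $O(k^3)$ operations modulo $\sigma_c$. It gives $Q_c$ and $A_c$ with the stated properties. It also gives a matrix $B_c$ that maps $(z_c,p_{c+1},D_c)$ to $D_{c+1}$ and to the outputs in block $c$. The total time is $\sum_c\Ot(k^3N/(ck))=\Ot(Nk^2)$.

Now compute the vectors $p_c$ for all $n$ labels, in decreasing order of $c$. Block $c$ costs one matrix product modulo $\sigma_c$, so the total is $\Ot((N/k)\mm(n,k,k))$. Once $D_1$ is known for all labels, applying $B_1,B_2,\dots$ gives all outputs outside block $0$ in the same time.

\paragraph{Step 2: block $0$ as a short linear combination.} It remains to evaluate $\Gamma_0$. Its inputs are $z_0,p_1,\eta$. Its outputs are $D_1$ and the first $2k$ coordinates of the new label. These are $O(k)$ wires whose moduli have total length $\Ot(N)$. Put $\sigma=\sigma_1$, $\ell=\lceil N/k\rceil$ and $J=\{j_1,\dots,j_k\}$.

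For $f\in R^n$ let $w(f)\in K^J$ be the restriction of $P_0^{-1}f$ to $J$. The matrix $P_{t-1}-P_0$ vanishes outside the columns $J$. Hence so does row $j_t$ of $P_{t-1}^{-1}P_0=I-P_{t-1}^{-1}(P_{t-1}-P_0)$. Calling this row $E_t$, we get
\begin{equation}\label{e:E}
(P_{t-1}^{-1}f)_{j_t}=E_t\,w(f).
\end{equation}
The entries of $E_t$ have absolute value at most $n4^{O(d)}$. They are obtained from the $O(k^2)$ values $(P_{t-1}^{-1})_{j_t,i_{t'}}$. We find these in $\Ot(Nk^2)$ time by pushing the labels $\lambda_{i_{t'}}$.

For arbitrary $z$, $p$ and $w\in K^J$, let $\Psi(z,p,w)$ be the output of $\Gamma_0$ on $z$, $p$ and $\eta_t=\kappa_tE_tw$. This map is $R$-linear. For $f\in\{e_1,\dots,e_n\}$ we need $\Psi(z_0,p_1,w(f))$.

Cut the numerators of $z_0$ into digits of length $\ell$. This writes $z_0=\sum_a y_a\zeta^a$ with $O(k)$ digits $y_a$. The vectors $\zeta^a$ have the form $X^{\ell m}e_i/s_i$ and do not depend on $f$. By Lemma~\ref{l:min} there is $f_a\in R^n$ with $\lambda(f_a)=(\zeta^a,0)$. Adding multiples of the vectors $P_0e_j$, $j\in J$, does not change $\lambda(f_a)$. So we may assume that $w(f_a)_j$ is a chosen representative of $[\rho_j,(\zeta^a,0)]$ of absolute value at most $1/2$. We compute these representatives in $\Ot(Nk^2)$ time; $f_a$ itself is never needed.

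Define the \emph{carry vector} $q=\sigma\bigl(w(f)-\sum_ay_aw(f_a)\bigr)$. Then
\begin{equation}\label{e:carry}
q_j/\sigma\equiv[\rho_j,(0,z_1,z_2,\dots)]\in C_\sigma .
\end{equation}
Hence $q\in R^J$. Since $w(f)$ is small, the entries of $q$ have length $O(\ell)$. Write $p_1=\sum_b\pi_be_b/\sigma$ with $\pi_b$ reduced modulo $\sigma$. By linearity,
\begin{equation}\label{e:head}
\Psi(z_0,p_1,w(f))=\sum_a y_a\Psi(\zeta^a,0,w(f_a))+\sum_b\pi_b\Psi(0,e_b/\sigma,0)+\sum_{j\in J}q_j\Psi(0,0,e_j/\sigma).
\end{equation}
This combines $O(k)$ fixed vectors with coefficients of length $O(\ell)$.

\paragraph{Step 3: the fixed vectors.} We compute each of them in $\Ot(Nk)$ time.

The vector $\Psi(\zeta^a,0,w(f_a))$ is read from the run of $f_a$, in which $p_1=0$. We simulate this run. Before ladder $t$ we know $\lambda^{t-1}(f_a)$, and pairing it with $\rho^{t-1}_{j_t}$ gives the class of $(P_{t-1}^{-1}f_a)_{j_t}$. Evaluating~\eqref{e:E} with entries rounded beforehand to $O(d+\log n)$ places gives this value with error below $1/2$, in $\Ot(kd)$ time. Fact~\ref{f:round} yields it exactly, and with it $\eta_t$.

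When evaluating $\Psi(0,e_b/\sigma,0)$, all wires lie in $C_\sigma$.

The evaluation of $\Psi(0,0,e_j/\sigma)$, multiplied by $\sigma$, agrees with the run of $P_0e_j$. So a wire with modulus $m$ lies in $C_{\sigma m}$, and all lengths exceed those in a run by only $O(\ell)$. Thus the last two kinds of vectors can be evaluated directly on $\Gamma_0$.

\paragraph{Step 4: all labels at once.} One matrix product per block gives the classes~\eqref{e:carry} for all $f$ and $j$, as in Step 1. Rounding the $w(f_a)_j$ to $O(\ell)$ places, one more product gives all sums $\sum_ay_aw(f_a)_j$ with error at most $1/8$. As $w(f)$ is small, we know $q_j/\sigma$ with error at most $3/8$. Fact~\ref{f:round} gives $q$.

Write each coordinate of the fixed vectors over the denominator $\sigma m$, where $m$ is the modulus of that output wire. Cut the numerators into digits of length $\ell$, which gives $\Ot(k)$ digits per vector. Then~\eqref{e:head}, for all $n$ labels, is a product of an $n\times O(k)$ matrix and an $O(k)\times\Ot(k)$ matrix with entries of length $O(\ell)$. Reassembling and reducing the results takes $\Ot(N)$ time per label. The step costs $\Ot(\ell\cdot\mm(n,k,k))$.
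\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:smith}(1)]
Scale and initialize as in part (2). Values $k>n/3$ in the definition of $T(n)$ are asymptotically no better than $k=1$, so let $k\le n/3$. Keep the full labeling from an earlier moment, and the records of the at most $2k$ later updates. Any current label is obtained by pushing, in $\Ot(Nk)$ time. A query pairs two current labels. An update of entry $(i,j)$ obtains the current $\lambda_i$ and $\rho_j$, computes $\gamma$, and calls Lemma~\ref{l:update}. This gives the new record and invariant factors.

Whenever $k$ more records are complete, apply Lemma~\ref{l:batch} to them, spreading the work over the next $k$ updates. The labelings are the same however they are computed, so later records stay valid. Each operation takes $\Ot(Nk+N\mm(n,k,k)/k^2)$ time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:fnf}]
For $P=xI-A$, the entries of $P^{-1}$, $P^{-1}a$ and $b^TP^{-1}$ have negative degree and so are small. Both algorithms therefore run without scaling, and Lemma~\ref{l:fnf} converts between labelings and FNFs. The initial FNF is computed deterministically in $\Ot(n^\omega)$ time~\cite{Sto01}. The entries of the powers are the expansion coefficients of $(P^{-1})_{i,j}$.
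\end{proof}

\section{Representing graphs with integer and polynomial matrices}
\begin{proof}[Proof of Theorem~\ref{t:det}]
Let $q=\lceil1/\epsilon\rceil$ and $\beta=(2n)^{q+1}$. Let $P$ have diagonal entries $\beta^W$, and the entry $-\beta^{W-w(uv)}$ for every edge $uv$. Then $y=\beta^W(P^{-1})_{s,t}$ is the sum of $\beta^{-w(\pi)}$ over all walks $\pi$ from $s$ to $t$. There are at most $n^j$ such walks of weight $j$. So the sum converges, and Theorem~\ref{t:smith} applies with $d=O(qW\log n)$.

We have $y\ne0$ exactly when $t$ is reachable from $s$. With $q=W=1$ this proves (1). If $\Delta=\dist(s,t)$ is finite and positive, then
\[
(2n)^{-(q+1)\Delta}\le y\le 2(n/\beta)^\Delta\le(2n)^{-q\Delta}.
\]
So the largest integer $D$ with $y\le(2n)^{-qD}$ lies in $[\Delta,(1+\epsilon)\Delta]$. This proves (2).

For (3), maintain the determinant of the Laplacian $L$ with one row and column removed. In a connected graph, $z^TLz\ge\|z\|^2/n^2$ for all real $z$. Insert an edge by changing first the diagonal entries and then the others, and delete it in the reverse order. Every intermediate matrix $Q$ satisfies $z^TQz\ge z^TLz$, where $L$ belongs to the graph without the edge. Hence $\|Q^{-1}\|\le n^2$, and $d=O(\log n)$ suffices.
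\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:weights}]
Use a prime field of size $(nW)^{C}$ for a large constant $C$, up to a factor of two, and a random element $r_e$ for each edge. By the Schwartz--Zippel lemma, w.h.p.\ each nonzero polynomial in the $r_e$ considered below stays nonzero. If a polynomial matrix has an invertible leading coefficient matrix, the entries of its inverse have degree at most $0$. Theorem~\ref{t:smith} then applies.

(1) We may assume that $n$ is even. After shifting the weights and doubling $W$, they lie in $[0,W]$. Add vertices $a_1,\dots,a_n$ adjacent to all original vertices, and vertices $b_1,\dots,b_n$ with edges $a_ib_i$. Add also \emph{switches} $b_{2i-1}b_{2i}$ for $i\le m$. All added edges have weight $0$. The perfect matchings of the new graph restrict to exactly those matchings of $G$ that miss at most $2m$ vertices. We keep $m$ minimal such that a perfect matching exists.

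Let $B(y)$ be the Tutte matrix of the new graph, with entries $\pm r_ey^{w(e)}$~\cite{Lov79}. Maintain $P(x)=x^WB(1+1/x)$, whose leading coefficient matrix is $B(1)$. A change of variable turns $\det P$ into $\det B=\operatorname{Pf}(B)^2$, and Newton iteration gives $\operatorname{Pf}(B)$ up to a scalar. Both take $\Ot(nW)$ time. The exponents occurring in $\operatorname{Pf}(B)$ are the weights of the perfect matchings.

An edge $e$ is updated by two entry updates. If the graph without $e$ has a perfect matching, then $\det B(1)$ is a nonzero polynomial throughout, as one sees by setting $r_e=0$. So to update $G$, first add a switch if $m<n/2$, then change the edge, and then try to remove up to two switches. One query tells us what $\det P$ would become after an entry update. If its degree would drop, we abandon that removal and undo any part of it already made. Thus $B(1)$ stays invertible, and a removal succeeds exactly when a perfect matching remains.

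(2) Let $B(y)=I-(r_{uv}y^{w(uv)})_{uv\in E}$, as in~\cite{San05}. The monomials of $\det B$ correspond to collections of disjoint cycles. Those of $\operatorname{adj}(B)_{s,t}$ correspond to an $s$--$t$ path together with such a collection disjoint from it. So there is a negative cycle exactly when $\det B$ has a negative power of $y$. Otherwise $\det B$ has a nonzero constant term, and $\dist(s,t)$ is the order of $(B^{-1})_{s,t}$ at $y=0$. Maintain $P(x)=x^W(x+1)^WB(1+1/x)$. It has degree $2W$, and its leading coefficient matrix $B(1)$ is invertible w.h.p.
\end{proof}

\section{Faster exact distances}
We use two known results, over a prime field of sufficiently large polynomial size.

\begin{fact}[\cite{KS23}]\label{f:ks}
Let $A_{u,v}=x_{u,v}y_v$ if $u=v$ or $uv\in E$, and $A_{u,v}=0$ otherwise, with all $x_{u,v},y_v$ random. W.h.p.\ $A$ is generic, and for $j<n$ we have $(A^j)_{u,v}\ne0$ exactly when $\dist(u,v)\le j$. Given an FNF of a generic $A$, after $\Ot(n^2)$ preprocessing, the $S\times S'$ submatrices of $A^1,\dots,A^h$ can be computed in $\Ot(h\cdot\mm(|S|,n/h,|S'|))$ time for any $h\le n$.
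\end{fact}

\begin{fact}[\cite{BKP26}]\label{f:bkp}
Given an FNF of a generic matrix and $r$ entry updates, each of which keeps it generic, an FNF of the result can be computed w.h.p.\ in $\Ot((n/r)\mm(n,r,r))$ time.
\end{fact}

Put $\Delta=\lceil n/r\rceil$ and $h=2\Delta$. Sample a set $H$ of $\Ot(r)$ vertices. For every version of the graph and every pair of vertices, fix a shortest path. W.h.p.\ $H$ contains one of any $\Delta$ consecutive vertices on each of these paths~\cite{UY91}.

All polynomials in this section are taken modulo $x^h$. Let $Z_t=(I-xA_t)^{-1}$ after $t$ updates. If update $t$ adds $\delta_t$ to entry $(i_t,j_t)$, then
\[
Z_t=Z_{t-1}+p_tq_t^T,\quad p_t=c_tZ_{t-1}(V,i_t),\quad q_t^T=Z_{t-1}(j_t,V),\quad c_t=\frac{x\delta_t}{1-x\delta_tZ_{t-1}(j_t,i_t)}.
\]
The next lemma combines the lazy inverse of~\cite{San04,BNS19} with Fact~\ref{f:ks}.

\begin{lemma}\label{l:rows}
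With $\Ot(n^\omega)$ preprocessing and $\Ot(nk+\frac{n}{rk}\mm(n,r,k))$ update time, one can maintain $Z_{t_1}(H,H)$ for some $t_1\ge t-2k$, and the restrictions to $H$ of $p_\tau,q_\tau$ for $t_1<\tau\le t$. For any $u,v$, one can compute $Z_t(u,v)$, $Z_t(u,H)$ and $Z_t(H,v)$ in $\Ot(nk)$ time.
\end{lemma}
\begin{proof}
We also store an FNF of $A_{t_0}$, where $0\le t_1-t_0=O(r)$, the full vectors $p_\tau,q_\tau$ for $t_0<\tau\le t_1$, and the tables $Z_{t_1}(V,H)$ and $Z_{t_1}(H,V)$. An entry of $Z_{t_1}$ then costs $\Ot(n+rh)=\Ot(n)$. Initially the tables cost $\Ot(h\mm(n,r,r))=\Ot(n^\omega)$.

For a vertex $v$ and $t_1<\tau\le t$,
\begin{equation}\label{e:rec}
p_\tau(v)=c_\tau\Bigl(Z_{t_1}(v,i_\tau)+\sum_{t_1<\tau'<\tau}p_{\tau'}(v)\,q_{\tau'}(i_\tau)\Bigr).
\end{equation}
An analogous recurrence gives $q_\tau(v)$ from the values $p_{\tau'}(j_\tau)$. We store $c_\tau$, $q_{\tau'}(i_\tau)$ and $p_{\tau'}(j_\tau)$ when update $\tau$ is made. So all pending values $p_\tau(v),q_\tau(v)$ cost $\Ot(kn+k^2h)=\Ot(nk)$. From them and the tables we get $Z_t(v,H)$ and $Z_t(H,v)$ in $\Ot(k|H|h)=\Ot(nk)$ time, and single entries likewise. An update does this for its two endpoints, which yields everything it has to store.

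Every $k$ updates we advance $t_1$ by $k$. The $k$ rows and columns of $Z_{t_1}$ needed in the recurrences cost $\Ot(h\mm(n,r,k))$, by Fact~\ref{f:ks} and a product with the stored vectors. Solving~\eqref{e:rec} for all $v$ amounts to inverting a unitriangular $k\times k$ matrix and one more product. Updating the tables is a product of shape $n\times k\times|H|$. Both fit in the same bound.

Every $r$ updates we advance $t_0$ by Fact~\ref{f:bkp}. This is no more expensive per update, since $\mm(n,r,r)=O((r/k)\mm(n,r,k))$. The two computations are spread over the next $k$ and $r$ updates, respectively. As $r\ge2k$, we always have $t_0\le t_1$.
\end{proof}

\begin{lemma}\label{l:search}
Suppose the current matrix is given on $H$ as $Z(H,H)=Y+\sum_\tau p_\tau q_\tau^T$, with at most $2k$ terms in the sum. Given $Z(s,H)$, all distances $\dist(s,b)$, $b\in H$, can be computed w.h.p.\ in $\Ot(r^2+nk)$ time.
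\end{lemma}
\begin{proof}
Let $H_m=\{b\in H: m\Delta\le\dist(s,b)<(m+1)\Delta\}$. We read $H_0$ and its distances from $Z(s,H)$. The fixed shortest path to any $b\in H_{m+1}$ meets $H_m$. So we can find the layers in order and stop at the first empty one.

Suppose $H_0,\dots,H_m$ and their distances are known, and call the other vertices of $H$ \emph{open}. Draw random scalars $\alpha_a$ and define row vectors
\[
f=\sum_{a\in H_m}\alpha_a\,x^{\dist(s,a)-m\Delta}e_a^T,\qquad F=f\cdot Z(H,H).
\]
Let $j<h$. By Fact~\ref{f:ks}, w.h.p.\ the coefficient $[x^j]F_b$ is nonzero exactly when $\dist(s,a)+\dist(a,b)\le m\Delta+j$ for some $a\in H_m$. For open $b$, this is equivalent to $\dist(s,b)\le m\Delta+j$.

Compute the polynomials $\phi_\tau=f\cdot p_\tau$ in $\Ot(|H_m|kh)$ time. We have $F_b=(fY)_b+\sum_\tau\phi_\tau q_\tau(b)$, and the entries of $f$ are monomials. So one coefficient of $F_b$ costs $O(|H_m|+kh)$. Once we know that $b\in H_{m+1}$, binary search finds its distance from $O(\log h)$ coefficients.

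It remains to find $H_{m+1}$, the set of open $b$ with $[x^{h-1}]F_b\ne0$. At the start of the query, draw random scalars $\beta_b$ and build a balanced binary tree over $H$. For each $\tau$, every node stores $\sum\beta_bq_\tau(b)$ over the open leaves below it. Building the tree costs $O(|H|kh)$, and closing a leaf costs $\Ot(kh)$.

In round $m$, compute the scalars $\beta_b[x^{h-1}](fY)_b$ for all open $b$ and add them up the tree, in $O(|H_m||H|)$ time. The sum $\sum\beta_b[x^{h-1}]F_b$ over the open leaves below a node then costs $O(kh)$. W.h.p.\ it is nonzero exactly when one of these leaves is in $H_{m+1}$. Reusing the $\beta_b$ is safe, because the true layers do not depend on them. Descending from the root finds $H_{m+1}$ with $\Ot(|H_{m+1}|+1)$ tests.

The layers are disjoint, so the total time is $\Ot(|H|^2+|H|kh)=\Ot(r^2+nk)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:dist}]
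Process updates by Lemma~\ref{l:rows}. For a query $(s,v)$, compute $Z(s,v)$, $Z(s,H)$ and $Z(H,v)$. The lowest exponent of an entry $Z(a,b)$ equals $\dist(a,b)$ if this distance is below $h$, and the entry is zero otherwise. This settles the case $\dist(s,v)<h$.

Otherwise, if $v$ is reachable, one of the last $\Delta$ vertices of the fixed shortest path lies in $H$. Run Lemma~\ref{l:search} and return the minimum of $\dist(s,b)+\dist(b,v)$ over the $b\in H$ with $Z(b,v)\ne0$, or $\infty$ if no such sum is finite.
\end{proof}

\end{document}
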